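\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{cor}[Theorem]{Corollary}
\newtheorem{lem}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[Theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\ii}{\mathrm i}\newcommand{\e}{\mathbf e}\newcommand{\s}{\mathsf s}
\newcommand{\Vol}{\operatorname{Vol}}\newcommand{\CS}{\operatorname{CS}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Quantum Modularity of Witten--Reshetikhin--Turaev Invariants\\ for Hyperbolic Fillings of Fundamental Shadow Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

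\begin{document}
\maketitle

\begin{abstract}
The quantum modularity conjecture predicts that the Witten--Reshetikhin--Turaev (WRT) invariant of a closed hyperbolic $3$-manifold at $\gamma X$, for $\gamma\in\mathrm{SL}_2(\Z)$ and large rational $X$, is asymptotic to the WRT invariant at $X$ times a series whose exponential factor is given by the complex volume. We prove this relation, for roots of unity of odd order approaching any root of unity of odd order, for all Dehn fillings of fundamental shadow links along slopes longer than an absolute constant. These include integral homology spheres of arbitrarily large volume. We also determine exponentially smaller terms, which come from other flat connections. Their coefficients are WRT invariants with coloured core geodesics. The proof rests on a factorization of the quantum $6j$-symbol at $\gamma X$ into the $6j$-symbol at $X$ and an even entire function.
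\end{abstract}

\section{Introduction}

Modular properties of Witten--Reshetikhin--Turaev (WRT) invariants were first found by Lawrence--Zagier~\cite{LZ} for the Poincar\'e homology sphere, and then by Hikami~\cite{Hi} for Brieskorn spheres. Mori--Murakami~\cite{MM} went beyond star-shaped plumbings: using the homological blocks of~\cite{GPPV}, they showed that the WRT invariants of unimodular H-graphs give quantum modular forms of depth two. Murakami~\cite{Mu} treated all negative definite plumbed manifolds. All of these manifolds have simplicial volume zero, and the proofs go through false theta functions.

Much less is known in the hyperbolic case. For hyperbolic knots, Zagier~\cite{Z} conjectured a modular relation that contains the volume conjecture, and Bettin--Drappeau~\cite{BD} proved it for the hyperbolic knots other than $7_2$ with at most seven crossings. Garoufalidis--Zagier~\cite{GZ} refined the conjecture by adding exponentially smaller terms indexed by flat connections. The conjecture for closed manifolds is due to Wheeler~\cite{Wh}, who proved it for one surgery on the figure-eight knot. Putrov--Singh~\cite{PS} stated a version for all geometric manifolds and proved it for Brieskorn spheres and some other examples.

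A special case of the conjecture is the volume conjecture of Chen--Yang~\cite{CY}, which concerns the roots $e^{4\pi\ii/N}$. It holds for the hyperbolic surgeries on the figure-eight knot by Ohtsuki~\cite{O} and Wong--Yang~\cite{WY8}. Recently Shen~\cite{Sh} proved it for the sufficiently long integral fillings of a fixed fundamental shadow link, and Meng--Wu--Yang--Yang~\cite{MWYY} treated fillings of such links with big volume. In this special case the invariant on the other side of the modular relation is $\pm1$, so the modularity itself is not visible.

In this paper we prove the modular relation, together with a refinement, for a large class of closed hyperbolic manifolds. As far as we know, it has not been established before for any infinite family of them.

We now describe the class. A fundamental shadow link $\mathcal L=\mathcal L_1\cup\dots\cup\mathcal L_\ell$ has a complement made of blocks, each consisting of two regular ideal octahedra (Section~\ref{sec:FSL}). Let $M$ be the closed manifold obtained by filling the cusps along slopes $s_1,\dots,s_\ell$. Let $|s_i|$ be the length of $s_i$ on the cusp section that meets the octahedra in unit squares.

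We write $\e(z)=e^{2\pi\ii z}$. Let $Z(M;x)$ be the $\mathrm{SO}(3)$ WRT invariant at $q=\e(x)$, where $x\in\Q\smallsetminus\Z$ has odd denominator. Let $Z^\vee(M;X)$ be the $\mathrm{SU}(2)$ WRT invariant at $q^{1/4}=\e(X/4)$, where $X\in\Q\smallsetminus\Z$ has odd numerator. The normalizations are given in Section~\ref{sec:WRTdef}. Fix
\begin{equation}\label{eq:gamma}
\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathrm{SL}_2(\Z),\qquad c>0,\qquad a\equiv d\equiv0\pmod 8,
\end{equation}
and put $H=X+d/c$. Every matrix with $c$ positive and odd can be brought to this form by multiplying on both sides by translations. Throughout, $X\to\infty$ means that $X$ tends to $+\infty$ through non-integral rationals with odd numerators and bounded denominators.

\begin{Theorem}\label{thm:main}
There is an absolute constant $L$ with the following property. If $|s_i|\ge L$ for all $i$, then $M$ is hyperbolic, and for each $\gamma$ as in \eqref{eq:gamma} there is a series $\Phi_\gamma\in\C[[H^{-1}]]$ such that
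\[
Z(M;\gamma X)\ \sim\ Z^\vee(M;X)\,e^{VH/2\pi}\,\Phi_\gamma(H)\qquad(X\to\infty).
\]
Here $V$ is independent of $\gamma$ and $V\equiv\Vol(M)+\ii\CS(M)\pmod{\ii\pi^2\Q}$. If $c=1$, the constant term of $\Phi_\gamma$ is not zero.
\end{Theorem}

The symbol $\sim$ means that keeping $K$ terms of the series leaves an error $O(e^{\Vol(M)H/2\pi}H^{-K})$. The sign of the Chern--Simons invariant depends only on orientation conventions. The Chen--Yang growth rate is the case where $c=1$ and $X$ has denominator $2$.

For an integral homology sphere, both gauge groups give the same function $\tau_M(q)$ on roots of unity, normalized by $\tau_{S^3}=1$~\cite{Ha}. Put $\mathsf w(x)=\sin(\pi x)\,\tau_M(\e(x))$. The theorem then relates this function to itself.

\begin{cor}\label{cor:ZHS}
Suppose that $M$ in Theorem~\ref{thm:main} is an integral homology sphere, and let $\gamma\in\mathrm{SL}_2(\Z)$ have $c$ positive and odd. There is a series $\Phi'_\gamma\in\C[[H^{-1}]]$, with non-zero constant term if $c=1$, such that
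\[
\mathsf w(\gamma X)\ \sim\ (cX+d)^{1/2}\,\mathsf w(X)\,e^{VH/2\pi}\,\Phi'_\gamma(H)
\]
as $X$ tends to $+\infty$ through non-integral rationals of bounded denominator for which $\gamma X$ has odd denominator.
\end{cor}

By Costantino--Thurston~\cite{CT}, every link in a closed oriented $3$-manifold is contained in a link whose complement is that of a fundamental shadow link. So every such manifold contains links all of whose long surgeries are covered by Theorem~\ref{thm:main}. Starting from $S^3$ and performing $1/n$ surgeries with large $n$, one component after another, we obtain integral homology spheres of arbitrarily large volume to which Corollary~\ref{cor:ZHS} applies.

The proof has three steps.
\begin{enumerate}
\item[\emph{Step} 1.] We show that the $6j$-symbol at $\gamma X$ equals the $6j$-symbol at $X$ times an even entire function $\Psi$, up to an exponentially smaller error (Proposition~\ref{prop:factor}). This needs a sharp upper bound for all $6j$-symbols. When $X$ has denominator at least $3$, the termwise estimate of the Racah sum used in~\cite{BDKY} fails. We instead write the square of the symbol as a product of two sums with opposite exponents (Lemma~\ref{lem:bound}).
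\item[\emph{Step} 2.] We estimate Gaussian transforms of products of the functions $\Psi$, and we identify their saddle points with hyperbolic cone structures (Section~\ref{sec:Gauss}).
\item[\emph{Step} 3.] We show that the modular group actions at $\gamma X$ and at $X$ are intertwined exactly (Lemma~\ref{lem:Zak}). Dehn filling at $\gamma X$ then becomes Dehn filling at $X$ together with a Gaussian transform. The terms that would exceed the volume carry the colour $0$ at $X$, and so they vanish.
\end{enumerate}
The role of evenness in this cancellation was pointed out by Chen--Murakami~\cite{CM}. Shen~\cite{Sh} proved evenness with exponential accuracy at the roots $e^{4\pi\ii/N}$, by a method different from ours.

Our second result shows the other flat connections. For $m\in\Z_{>0}^\ell$, let $Z^\vee(M,m;X)$ be the $\mathrm{SU}(2)$ invariant of $M$ with the $i$th core curve coloured by the $m_i$-dimensional representation. Let $l_i$ be the length of the $i$th core geodesic.

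\begin{Theorem}\label{thm:refined}
There are absolute constants $L,\delta>0$ with the following property. If $|s_i|\ge L$ for all $i$ and $\gamma$ is as in \eqref{eq:gamma}, there are functions $\Omega_m$ of a large real variable such that
\begin{equation}\label{eq:refined}
Z(M;\gamma X)=\sum_{m\in\Z_{>0}^\ell}Z^\vee(M,m;X)\,\Omega_m(H)+O\big(e^{(\Vol(M)-\delta)H/2\pi}\big)\qquad(X\to\infty),
\end{equation}
and the following hold.
\begin{enumerate}
\item[$(i)$] Uniformly in $m$, we have $\Omega_m(H)=O\big(H^{\ell/2}e^{\Vol(M)H/2\pi}\prod_ie^{-(m_i-1)l_iH/2}\big)$.
\item[$(ii)$] If $m_i\le|s_i|/L$ for all $i$, then $M$ has a hyperbolic cone structure $M_m$ with cone angles $2\pi m_i$ along the cores, and
\[
\Omega_m(H)\sim e^{V_mH/2\pi}\Phi_{\gamma,m}(H),\qquad \Re V_m=\Vol(M_m),\qquad\Phi_{\gamma,m}\in\C[[H^{-1}]].
\]
If $c=1$, the constant term of $\Phi_{\gamma,m}$ is not zero.
\end{enumerate}
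\end{Theorem}

The holonomy of $M_m$ is a flat $\mathrm{PSL}_2(\C)$ connection on $M$. For a fixed link and fixed $m$, the difference $\Vol(M)-\Vol(M_m)$ tends to $0$ as the slopes get longer. So \eqref{eq:refined} contains arbitrarily many subleading exponentials above its error term.

We note what is not proved. We do not treat $\gamma X$ with even denominator, or even $c$. For $c>1$ we do not exclude $\Phi_\gamma=0$. We do not study the arithmetic of the coefficients of $\Phi_\gamma$, and we do not compute $L$.

Section~\ref{sec:pre} recalls the invariants, the links and two classical identities, and Section~\ref{sec:notation} fixes notation. Sections~\ref{sec:factor}, \ref{sec:Gauss} and~\ref{sec:WRT} carry out Steps 1, 2 and 3.

\section{Preliminaries}\label{sec:pre}

\subsection{Witten--Reshetikhin--Turaev invariants}\label{sec:WRTdef}

We follow~\cite{BHMV,KL,Tu}. Let $x\in\Q$ have denominator $k\ge2$. We use the Kauffman bracket at $A=\e(x/4)$ and put $[n]=\sin(\pi nx)/\sin(\pi x)$. The colour $n$ is the $n$-dimensional one, that is, the $(n-1)$st Chebyshev cable. There are two theories:
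\[
\begin{array}{llll}
\mathrm{SU}(2):&x\text{ has odd numerator},&\text{colours }1,2,\dots,k-1,&\mathcal D=\sqrt{2k}/(2\sin\pi x);\\[2pt]
\mathrm{SO}(3):&k\text{ is odd},&\text{colours }1,3,\dots,k-2,&\mathcal D=\sqrt{k}/(2\sin\pi x).
\end{array}
\]
In both, put
\[
\mathcal S_{nn'}=(-1)^{n+n'}\frac{[nn']}{\mathcal D},\qquad \vartheta(n)=\e\Big(\frac{n-1}4+\frac{(n^2-1)x}8\Big),\qquad\mathcal T=\operatorname{diag}\big(\vartheta(n)^2\big).
\]
The matrices $\mathcal S,\mathcal T$ are unitary, and $(\mathcal S\mathcal T)^3$ is a scalar $\kappa$. Suppose that $M$ is surgery on a framed link $\mathcal K\subset S^3$ of signature $\sigma$, and let $\mathcal K'$ be a coloured framed link in its complement. The invariant of $(M,\mathcal K')$ is
\[
\mathcal D^{-1}\kappa^{-\sigma}\sum_{n}\langle\mathcal K(n)\cup\mathcal K'\rangle\prod_i\mathcal S_{1n_i},
\]
where $n$ runs over the colourings of $\mathcal K$. For an integral homology sphere and $\mathcal K'=\varnothing$, it equals $\tau_M(\e(x))/\mathcal D$.

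\subsection{Quantum \texorpdfstring{$6j$}{6j}-symbols}

Number the edges of the tetrahedral graph so that its vertices are $123$, $156$, $246$, $345$. The opposite pairs are $14$, $25$, $36$, and $e'$ denotes the edge opposite to $e$. Define linear forms in $v=(v_1,\dots,v_6)$ by $Q_0=0$ and
\begin{gather*}
2T_1=v_1+v_2+v_3,\quad 2T_2=v_1+v_5+v_6,\quad 2T_3=v_2+v_4+v_6,\quad 2T_4=v_3+v_4+v_5,\\
2Q_1=v_1+v_2+v_4+v_5,\quad 2Q_2=v_1+v_3+v_4+v_6,\quad 2Q_3=v_2+v_3+v_5+v_6.
\end{gather*}
Then $\sum T_i=\sum Q_j$ and
\begin{equation}\label{eq:TQ}
v_1=T_1+T_2-Q_3=Q_1+Q_2-T_3-T_4,\qquad v_4=T_3+T_4-Q_3=Q_1+Q_2-T_1-T_2.
\end{equation}
Given $n\in\Z^6$, evaluate these forms at $\nu=n-(1,\dots,1)$. We call $n$ \emph{admissible} if the $T_i$ are integers, $T_i\le k-2$, and $T_i\le Q_j$ for $1\le j\le3$. In that case put
\begin{equation}\label{eq:6j}
\begin{gathered}
G(n)=\mathcal D\,R\prod_{i=1}^4\Delta_i,\qquad \Delta_i^2=(-1)^{T_i}\frac{\prod_{j=1}^3[Q_j-T_i]!}{[T_i+1]!},\\
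R=\sum_{z}\frac{(-1)^z[z+1]!}{\prod_{i=1}^4[z-T_i]!\prod_{j=1}^3[Q_j-z]!},
\end{gathered}
\end{equation}
where $\max T_i\le z\le\min_{j\ge1}Q_j$. Otherwise put $G(n)=0$. Terms with $z>k-2$ vanish. The number $\Delta_i^2$ depends only on the three colours at the $i$th vertex, and we may choose its square root arbitrarily for each unordered triple.

Let $\Lambda(\zeta)=-\int_0^\zeta\log|2\sin t|\,dt$. It is odd and $\pi$-periodic, and it extends holomorphically from $(0,\pi)$ to $0<\Re\zeta<\pi$. Put $v_8=8\Lambda(\pi/4)$. The function $4\Lambda(\zeta)+4\Lambda(\pi/2-\zeta)$ on $\R/\pi\Z$ has maximum $v_8$, attained only at $\pi/4$, and this maximum is non-degenerate. For $\theta\in\C^6$ near $0$, let $F(\theta)$ be the critical value near $\zeta=\pi/4$ of
\begin{equation}\label{eq:F}
\sum_{i=1}^4\Lambda(\zeta-T_i(\theta))+\sum_{j=0}^3\Lambda\Big(\frac\pi2+Q_j(\theta)-\zeta\Big)-\frac12\sum_{i=1}^4\sum_{j=0}^3\Lambda\Big(\frac\pi2+Q_j(\theta)-T_i(\theta)\Big).
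\end{equation}
Since $\Lambda''=-\cot$, a Taylor expansion gives
\begin{equation}\label{eq:Taylor}
F(\theta)=v_8-\frac14\sum_e\theta_e^2+O(|\theta|^3).
\end{equation}
For small $\theta_e>0$, the number $F(\theta)$ is the volume of the truncated hyperideal tetrahedron with dihedral angles $\theta_e$. This is the formula of Murakami--Yano and Ushijima, in the form used in~\cite{Co1}. By the Schl\"afli formula, the edge lengths of this tetrahedron are $-2\partial_eF$.

\subsection{Fundamental shadow links}\label{sec:FSL}

A \emph{block} is $S^3$ with a planar tetrahedral graph, minus small balls about the four vertices. Take finitely many blocks and glue their boundary spheres in pairs, by orientation-reversing maps that match the equators and the three marked points. Assume that the result is connected. The edges then form a \emph{fundamental shadow link} $\mathcal L$ in a connected sum of copies of $S^1\times S^2$~\cite{CT}. Let $t_i$ be the number of edges in $\mathcal L_i$. If $v$ is a vector indexed by the components, $v_B$ denotes the six entries carried by the edges of the block $B$.

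Call a gluing \emph{twisted} if it exchanges the upper and lower hemispheres. Let $\iota_i\in\{0,1\}$ be the parity of the number of times that $\mathcal L_i$ crosses a twisted sphere. The planar strips along $\mathcal L_i$ form an annulus or a M\"obius band, and adding $\iota_i$ positive half twists gives a framing $\mathfrak l_i$. Let $\mathfrak m_i$ be the meridian. For a slope $s_i=p_i\mathfrak m_i+r_i\mathfrak l_i$ we have
\[
|s_i|=|2P_i-\ii r_it_i|,\qquad P_i=p_i+\iota_ir_i/2,
\]
which may be taken as the definition of $|s_i|$. Our slopes are longer than $2$, so we may assume $r_i\ge1$.

The invariant of $\mathcal L$ with colours $n$ is $\prod_i\vartheta(n_i)^{\iota_i}\prod_BG(n_B)$, as one sees by cutting along the spheres; see~\cite{Co2,Tu,WY}. Each $\Delta$ occurs twice, so the choice of square roots does not matter. Write $p_i/r_i=w_1-1/(w_2-\dots-1/w_h)$ with $w_2,\dots,w_h\ge2$, and put $U_i=\mathcal S\mathcal T^{w_h}\cdots\mathcal S\mathcal T^{w_1}$. The filling is surgery on $\mathcal L_i$ and a chain of unknots, and the core is a meridian of the last component of this chain, which we give framing $0$. Hence the invariant of $M$ with cores coloured by $m$ is
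\begin{equation}\label{eq:statesum}
\kappa^{-\sigma}\sum_n\prod_i(U_i)_{m_in_i}\vartheta(n_i)^{\iota_i}\prod_BG(n_B),
\end{equation}
where the integer $\sigma$ does not depend on $x$ or on the gauge group. The formula for $\mathcal S_{nn'}$ extends the entries of $U_i$ to odd $2k$-periodic functions of each index. So \eqref{eq:statesum} is defined for all integers $m_i$ and is odd in each of them.

\subsection{The formulas of Pfaff--Saalsch\"utz and Sears}

Write $(\alpha)_j=[\alpha][\alpha+1]\cdots[\alpha+j-1]$, regarding $A$ and $A^{\alpha}$ as indeterminates. We use the following identities~\cite[(II.12), (III.15)]{GR}. First,
\begin{equation}\label{eq:PS}
\sum_{j=0}^l\frac{(-l)_j(\alpha)_j(\alpha')_j}{(1)_j(\beta)_j(\alpha+\alpha'+1-l-\beta)_j}=\frac{(\beta-\alpha)_l(\beta-\alpha')_l}{(\beta)_l(\beta-\alpha-\alpha')_l}.
\end{equation}
Second, let $\phi(\alpha;\beta)=\sum_{j=0}^l\frac{(-l)_j}{(1)_j}\prod_{i=1}^3\frac{(\alpha_i)_j}{(\beta_i)_j}$, where $\sum\beta_i=\sum\alpha_i+1-l$. Then
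\begin{multline}\label{eq:Sears}
\phi(\alpha;\beta)=\frac{(\beta_2-\alpha_1)_l(\beta_3-\alpha_1)_l}{(\beta_2)_l(\beta_3)_l}\\
\times\phi(\alpha_1,\beta_1-\alpha_2,\beta_1-\alpha_3;\ \beta_1,\alpha_1+1-l-\beta_2,\alpha_1+1-l-\beta_3).
\end{multline}

\section{Notation}\label{sec:notation}

Fix $\gamma$ as in \eqref{eq:gamma}. Then $b$ and $c$ are odd. Put
\[
Y=cX+d=cH,\qquad x=\gamma X=\frac ac-\frac1{c^2H}.
\]
If $X$ has odd numerator and denominator $D$, then $x$ has the odd denominator $k=DY$. From now on, $\mathcal D,\mathcal S,G,\dots$ refer to the $\mathrm{SO}(3)$ theory at $x$, and $\mathcal D^\vee,\mathcal S^\vee,G^\vee,\dots$ refer to the $\mathrm{SU}(2)$ theory at $X$. Statements that do not involve these two theories are meant for all large real $H$.

Let $\A=\R\times\Z/c\Z$, with the product of Lebesgue and counting measure, and let $\A_\C=\C\times\Z/c\Z$. Division by $2$ is well defined in these groups. For $u=(v,j)$ we call $\pi v/H$ the \emph{angle} and $j$ the \emph{class} of $u$. We write $f(\theta,j)$ for the value of a function $f$ at the point with angles $\theta$ and classes $j$. Put
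\[
\omega_1=(1/c,1),\qquad\omega_2=(H,d),\qquad\omega=\omega_2-\omega_1,\qquad \ip{(v,j)}{(v',j')}=\frac{ajj'}c-\frac{vv'}H\pmod 8.
\]
Then
\begin{equation}\label{eq:pairing}
\ip{\omega_1}{\omega_1}=x,\qquad\ip{\omega_1}{\omega_2}=b,\qquad\ip{\omega_2}{\omega_2}=-X,\qquad k\omega_1=D\omega_2.
\end{equation}
The angle of $n\omega_1-m\omega_2$ is $\pi(n/Y-m)$. The reader may keep in mind the case $\gamma X=-1/X$, where $\A=\R$, $\omega_1=1$ and $\omega_2=H=Y=X$.

We write $\|\cdot\|$ for the maximum norm, $|\cdot|$ for the Euclidean norm, and $E=e^{v_8H/\pi}$. A constant in front of an estimate, or in a power $H^{O(1)}$, may depend on $\gamma$, $D$ and the filled link. The constants $\rho,\delta,\eta,L$ and their variants are absolute, and so are the constants implied in exponents such as $e^{O(\rho)H}$.

\section{Factorization of quantum \texorpdfstring{$6j$}{6j}-symbols}\label{sec:factor}

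\subsection{Main results in this section}

For $n\in(1+2\Z)^6$ and $m\in\Z^6$, put
\[
\varepsilon(n,m)=\prod_e(-1)^{(n_e-1)(m_{e'}-1)/2}.
\]
Let $\chi(n,m)=1$ if $n/Y-m\in[-\frac12,\frac12)^6$, and $\chi(n,m)=0$ otherwise.

\begin{prop}\label{prop:factor}
There are absolute constants $\rho,\delta>0$ and an entire function $\Psi$ on $\A_\C^6$, even in each variable and depending only on $\gamma$ and $H$, such that the following hold.
\begin{enumerate}
\item[$(i)$] Uniformly for $\|\theta\|\le\rho$,
\[
\Psi(\theta,j)\sim e^{HF(\theta)/\pi}\sum_{r\ge0}a_r(\theta,j)H^{-r}
\]
with holomorphic $a_r$. If $c=1$, then $a_0$ has no zeros. The function $F$ is even in each variable, and the real part of its Hessian is at most $-\frac14$ times the identity.
\item[$(ii)$] For $\|\Im\theta\|\le\rho$,
\[
\Psi(\theta,j)=O\Big(H^6E\exp\big(8H\|\Im\theta\|-H|\Re\theta|^2/30\big)\Big).
\]
\item[$(iii)$] For a suitable choice of the square roots in \eqref{eq:6j} and all $m\in\Z^6$,
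\[
\sum_{n\in(1+2\Z)^6}\big|\chi(n,m)G(n)-\varepsilon(n,m)\,G^\vee(m)\,\Psi(n\omega_1-m\omega_2)\big|=O(Ee^{-\delta H}).
\]
\end{enumerate}
\end{prop}

In this section we call a quantity depending on angles $\theta\in\R^6$ \emph{negligible} if there are absolute $\rho_0,\delta_0>0$ such that it is $O(Ee^{-\delta_0H})$ for $\|\theta\|\le\rho_0$.

\subsection{Quantum factorials}

For $0\le n<k$ we have
\begin{equation}\label{eq:size}
\sum_{j=1}^n\log|2\sin\pi jx|=-\frac H\pi\Lambda\Big(\frac{\pi n}Y\Big)+O(\log H).
\end{equation}
To see this, split the sum into residue classes modulo $c$. Each part is a Riemann sum of a function with boundedly many monotone pieces, and each term is $O(\log H)$. Now use the relation $\sum_{r\bmod c}\Lambda((\zeta+\pi r)/c)=\Lambda(\zeta)/c$. The same proof works for real $H$ and $n\le Y/2$.

The function in the next lemma is a form of the quantum dilogarithm of level $c$~\cite{Di}.

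\begin{lem}\label{lem:s}
There are a sign $\epsilon$, depending only on $\gamma$, and a meromorphic function $\s$ on $\A_\C$ such that
\begin{gather*}
\s(u)=2\epsilon\sin(\pi\ip u{\omega_1})\,\s(u-\omega_1),\qquad \s(u+\omega_2)=-2\epsilon\sin(\pi\ip u{\omega_2})\,\s(u),\\
\s(u)\s(\omega-u)=1,\qquad\s(\omega/2)=1,\qquad\s(0)^{-2}=Y.
\end{gather*}
For angles in the strip $0<\Re\theta<\pi$, it is holomorphic and has no zeros. Locally uniformly there, $e^{H\Lambda(\theta)/\pi}\s(\theta,j)$ has an asymptotic expansion in powers of $H^{-1}$ with nowhere vanishing constant term.
\end{lem}

\begin{proof}
Let $\mathsf S$ be the double sine function, defined for $-1<\Re v<Y$ by
\[
\log\mathsf S(v)=\int_0^\infty\bigg(\frac{\sinh((Y-1-2v)t)}{2\sinh t\,\sinh Yt}-\frac{Y-1-2v}{2Yt}\bigg)\frac{dt}t.
\]
It extends meromorphically and satisfies~\cite{Ru}
\[
\mathsf S(v)=2\sin(\pi v/Y)\mathsf S(v-1),\qquad\mathsf S(v+Y)=-2\sin(\pi v)\mathsf S(v),\qquad\mathsf S(v)\mathsf S(Y-1-v)=1.
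\]
Replacing $t$ by $t/Y$ and expanding $1/\sinh(t/Y)$ gives the standard asymptotics: for $0<\Re\theta<\pi$ and bounded $v$, the function $e^{Y\Lambda(\theta)/\pi}\mathsf S(Y\theta/\pi+v)$ has an expansion in $Y^{-1}$ with constant term $(2\sin\theta)^{v+1/2}$.

For $u=(v,j)$, put $\s(u)=\pm\prod\mathsf S(v-r/c+r'H)$. The product is over the $c$ pairs $0\le r,r'<c$ with $j-r+dr'\equiv0\pmod c$, and the sign depends on $j$. The claims about the strip follow at once. A shift by $-\omega_1$ replaces the factor with $r=0$ by one with $r=c$, and a shift by $\omega_2$ does the same for $r'$. The map $u\mapsto\omega-u$ corresponds to $(r,r')\mapsto(c-1-r,c-1-r')$. So the three functional equations hold up to signs depending on $j$.

As $c$ is odd, we can choose the signs in the definition so that the sign $\epsilon$ in the first equation is constant and $\s(\omega/2)>0$. As $b$ is odd, the first equation shows that the signs in the other two do not change under $u\mapsto u+\omega_1$. Hence they are constant, and $u=\omega/2$ gives the reflection formula. If $\epsilon'$ is the sign in the second equation, then $\s(u+\omega)/\s(u)\to-\epsilon\epsilon'Y$ as $u\to0$. This limit is $\s(0)^{-2}>0$, so $\epsilon'=-\epsilon$.
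\end{proof}

Put $\{n\}=2\epsilon\sin\pi nx$ and $\{m\}^\vee=-2\epsilon\sin\pi mX$. By \eqref{eq:pairing} and Lemma~\ref{lem:s}, if $n,m\ge0$ and $0<n/Y-m<1$, then
\begin{equation}\label{eq:recip}
\{n\}!=\frac{\s(n\omega_1)}{\s(0)}=(-1)^{nm}\,\{m\}^\vee!\ \frac{\s(n\omega_1-m\omega_2)}{\s(0)}.
\end{equation}
This is a symmetric form of the reciprocity formula of Bettin--Drappeau~\cite{BD}.

For $u$ of small angle, choose a holomorphic $\mathsf r(u)$, continuous in $H$, with $\mathsf r(u)^2=\s(\omega/2+u)$ and $\mathsf r(u)\mathsf r(-u)=1$. Let $\mathbb W\subset\A$ be the set of elements with angle in $[\pi/8,3\pi/8]$. For $u\in\A_\C^6$ with small angles, put
\begin{gather*}
g(y,u)=\prod_{i=1}^4\s(y-T_i(u))^{-1}\prod_{j=0}^3\s\Big(\frac\omega2+Q_j(u)-y\Big)^{-1},\\
\psi(u)=\frac1{\sqrt{2Y}}\prod_{i=1}^4\prod_{j=0}^3\mathsf r(Q_j(u)-T_i(u))\int_{\mathbb W}g(y,u)\,dy.
\end{gather*}
The exponent of the whole integrand is $H/\pi$ times \eqref{eq:F}. So the saddle point method shows that $\psi$ has an expansion as in Proposition~\ref{prop:factor}$(i)$ on a polydisc of absolute radius. For $c=1$ there is only one class to sum over, and so $a_0\ne0$.

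\subsection{A proof of Proposition~\ref{prop:factor}\texorpdfstring{$(i)$ and $(ii)$}{(i) and (ii)}}

We first show that $\psi$ is almost even at lattice points. The argument is a finite analogue of Spiridonov's derivation of integral transformations from beta integrals~\cite{Sp}.

\begin{lem}\label{lem:even}
Let $u\in\A^6$ with $u_e\in\Z\omega_1$, and let $\bar u$ be obtained by changing the sign of $u_e$. Then $\psi(u)-\psi(\bar u)$ is negligible.
\end{lem}

\begin{proof}
By symmetry we may assume $e=1$ and $u_1=l\omega_1$ with $l\ge0$. In this proof, an integer $j$ added to an element of $\A$ stands for $j\omega_1$, and $[y]=\sin(\pi\ip y{\omega_1})/\sin\pi x$. Note that $[y+\omega_2]=-[y]$.

Suppose that $\alpha_1+\alpha_2+\beta_1+\beta_2=\omega-u_1$. Let $f(y)=\prod_{i=1,2}\s(\alpha_i+y)^{-1}\s(\beta_i-y)^{-1}$, and let $f^+$ be obtained by adding $u_1/2$ to all four parameters. We claim that
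\begin{equation}\label{eq:Bol}
\sum_{j=0}^l\frac{[l]!}{[j]!\,[l-j]!}\,f\Big(y+j-\frac{u_1}2\Big)=Cf^+(y),\qquad C=\prod_{i,i'}\s(\alpha_i+\beta_{i'})^{-1}.
\end{equation}
Put $A_i=\alpha_i+y-u_1/2$ and $B_i=\beta_i-y+u_1/2$, so that $A_1+A_2+B_1+B_2+l+1=\omega_2$. After division by $\{1\}^{2l}f^+(y)$, the claim becomes
\[
\sum_{j=0}^l\frac{[l]!}{[j]!\,[l-j]!}\prod_{i=1,2}(A_i+j+1)_{l-j}(B_i-j+1)_j=(A_1+B_1+1)_l(A_1+B_2+1)_l.
\]
This is \eqref{eq:PS} with $\alpha=-B_1$, $\alpha'=-B_2$ and $\beta=A_1+1$.

Evaluate $T_i,Q_j$ at $u$. By \eqref{eq:TQ} we can write $g(y,u)=f_1(y)f_2^+(y)$, where $f_1$ has parameters $(-T_1,-T_2;\frac\omega2,\frac\omega2+Q_3)$ and $f_2^+$ has parameters $(-T_3,-T_4;\frac\omega2+Q_1,\frac\omega2+Q_2)$. The constants in \eqref{eq:Bol} for $f_1$ and $f_2$ are
\[
C_1=\prod_{i=1,2}\prod_{j=0,3}\s\Big(\frac\omega2+Q_j-T_i\Big)^{-1},\qquad C_2=\prod_{i=3,4}\prod_{j=1,2}\s\Big(\frac\omega2+Q_j-T_i\Big).
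\]
Apply \eqref{eq:Bol} to $f_2$, shift $y$ in each term, and apply \eqref{eq:Bol} to $f_1$. We get
\[
C_2\int_{\mathbb W}f_1f_2^+\,dy=C_1\int_{\mathbb W}f_1^+f_2\,dy+(\text{terms from the ends of }\mathbb W).
\]
The end terms are negligible. Indeed, at the ends of $\mathbb W$ the exponent is below $v_8$ by a fixed amount, while by \eqref{eq:size} the growth rates of the binomial coefficients tend to $0$ with the angle of $u_1$.

Passing to $\bar u$ lowers $T_1,T_2,Q_1,Q_2$ by $u_1$. Hence $(f_1^+f_2)(y+u_1/2)=g(y,\bar u)$. By \eqref{eq:TQ}, it also negates and permutes the eight differences $Q_j-T_i$ in $C_1$ and $C_2$, and it fixes the other eight. So the product of the factors $\mathsf r$ is multiplied by $C_1/C_2$. These factors and $C_2^{-1}$ are $O(e^{O(\rho_0)H})$, and the lemma follows.
\end{proof}

We now turn $\psi$ into an entire and exactly even function, using sampling with a Gaussian multiplier~\cite{SS}.

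\begin{proof}[Proof of Proposition~\ref{prop:factor}$(i)$ and $(ii)$]
Lemma~\ref{lem:even} for $c=1$ shows that $F$ is even in each variable near $0$ in $\R^6$, and hence in $\C^6$. The bound on the Hessian follows from \eqref{eq:Taylor}.

Let $\rho_1>0$ be small, and put $N=\rho_1H$ and $K(v)=e^{-v^2/N}\sin(\pi v)/(\pi v)$. Suppose that $f$ is holomorphic with $|f|\le1$ on $|w|\le2N$, and let $v_0\in\R$. For $|v|\le N/100$, the residue theorem gives
\begin{equation}\label{eq:sampling}
f(v)-\sum_{w\in v_0+\Z,\ |w|\le N}f(w)K(v-w)=\frac{\sin\pi(v-v_0)}{2\pi\ii}\oint\frac{f(w)\,e^{-(w-v)^2/N}\,dw}{(w-v)\sin\pi(w-v_0)}=O(e^{-N/2}).
\end{equation}
Here the contour is the rectangle with horizontal sides $\Im w=\pm N$ and with vertical sides within distance $1$ of $\Re w=\pm N$, midway between points of $v_0+\Z$. For $|\Im v|\le N/2$ we also have
\begin{equation}\label{eq:K}
K(v)=O\big(e^{4|\Im v|-(\Re v)^2/N}\big).
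\end{equation}
For $u_e=(v_e,j_e)$, define
\[
\Psi(u)=\sum_{\substack{l\in\Z^6,\ \|l\|\le cN\\ l_e\equiv j_e\bmod c}}\psi(|l_1|\omega_1,\dots,|l_6|\omega_1)\prod_eK(v_e-l_e/c).
\]
This function is entire and even in each variable.

By \eqref{eq:Taylor}, $\psi=O(Ee^{O(\rho_1^2)H})$ for $\|v\|\le2N$. Use Lemma~\ref{lem:even} to remove the absolute values, and then apply \eqref{eq:sampling} in one variable after another. By \eqref{eq:K}, for $\|\theta\|\le\rho\le\rho_1/100$ we obtain
\[
\Psi-\psi=O\Big(H^6Ee^{8\rho H}\big(e^{-\delta_0H}+e^{(O(\rho_1^2)-\rho_1/2)H}\big)\Big).
\]
Choose $\rho_1$ small and then $\rho$ much smaller. The right side is then exponentially smaller than $e^{HF(\theta)/\pi}$, which proves $(i)$.

By \eqref{eq:Taylor} again, the coefficient with index $l$ is $O(Ee^{-|w|^2/2H})$, where $w=l/c$. We have $|w|^2/2H+|\Re v-w|^2/N\ge|\Re v|^2/3H$. So \eqref{eq:K} gives $(ii)$.
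\end{proof}

\subsection{A proof of Proposition~\ref{prop:factor}\texorpdfstring{$(iii)$}{(iii)}}

Let $\mathcal M$ be the set of $m\in\Z^6$ whose sum at each of the four vertices is odd. It contains every $m$ with $G^\vee(m)\ne0$.

\begin{lem}\label{lem:bound}
For every $\rho>0$ there is $\delta>0$, depending only on $\rho$, such that $G(n)=O(Ee^{-\delta H})$ whenever $\pi\|n/Y-m\|\ge\rho$ for all $m\in\mathcal M$.
\end{lem}

\begin{proof}
Let $n$ be admissible, and evaluate $T_i,Q_j$ at $\nu$. Put
\[
R'=\sum_{z=\max(T_3,T_4)}^{Q_3}\frac{(-1)^z[z+1]!\,[z+\nu_1-Q_1]!\,[z+\nu_1-Q_2]!}{[z+\nu_1+1-T_1]!\,[z+\nu_1+1-T_2]!\,[z-T_3]!\,[z-T_4]!\,[Q_3-z]!}.
\]
Define $R''$ in the same way, with $\nu_4$ in place of $\nu_1$ and with $(T_1,T_2)$ and $(T_3,T_4)$ exchanged. By \eqref{eq:TQ} and admissibility, all arguments are non-negative, and those in the denominators are less than $k$.

We may assume $T_3\ge T_4$. Put $z=T_3+j$ in $R$ and apply \eqref{eq:Sears}, cleared of denominators, with $l=Q_3-T_3$ and
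\[
\alpha=(T_3+2,\,T_3-Q_1,\,T_3-Q_2),\qquad\beta=(T_3-T_4+1,\,T_3-T_1+1,\,T_3-T_2+1).
\]
The result is
\[
R=\frac{[T_1+1]!\,[T_2+1]!}{[Q_3-T_1]!\,[Q_3-T_2]!\prod_{i=3,4}\prod_{j=1,2}[Q_j-T_i]!}\,R'.
\]
The six factorials in the denominator are those in the numerators of $\Delta_1^2$ and $\Delta_2^2$. So $R'=\pm\Delta_1^2\Delta_2^2R$, and by symmetry $R''=\pm\Delta_3^2\Delta_4^2R$. Therefore
\begin{equation}\label{eq:square}
|G(n)|^2=\mathcal D^2\,|R'R''|.
\end{equation}

Now evaluate $T_i,Q_j$ at $\xi=\pi\nu/Y$. Put
\[
\mathcal P^+=(T_1-\xi_1,\,T_2-\xi_1,\,T_3,\,T_4),\qquad\mathcal P^-=(0,\,Q_1-\xi_1,\,Q_2-\xi_1,\,Q_3),
\]
and $\mathcal H(\zeta)=\sum_{p\in\mathcal P^+}\Lambda(\zeta-p)-\sum_{p\in\mathcal P^-}\Lambda(\zeta-p)$. By \eqref{eq:size}, the $z$th term of $R'$ has modulus at most $H^{O(1)}e^{H\mathcal H(\pi z/Y)/\pi}$. By \eqref{eq:TQ}, the corresponding function for $R''$ is $-\mathcal H(Q_3-\zeta)$. Hence
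\[
|G(n)|^2\le H^{O(1)}\exp\Big(\frac H\pi(\max\mathcal H-\min\mathcal H)\Big).
\]

Let $0<\varphi<\pi$. The increment of $\Lambda$ over an interval of length $\varphi$ is at most $2\Lambda(\varphi/2)$, with equality only if the midpoint is $0$ modulo $\pi$. It is at least $-2\Lambda((\pi-\varphi)/2)$, with equality only if the midpoint is $\pi/2$ modulo $\pi$. So
\[
\mathcal H(\zeta+\varphi)-\mathcal H(\zeta)\le8\Lambda\Big(\frac\varphi2\Big)+8\Lambda\Big(\frac\pi2-\frac\varphi2\Big)\le2v_8.
\]
Since $0\in\mathcal P^-$, equality forces $\mathcal P^-\equiv0$ and $\mathcal P^+\equiv\pi/2$ modulo $\pi$. Then $\xi_1=T_1+T_2-Q_3\equiv2\xi_1$, so $\xi_1\equiv0$. It follows that all $T_i\equiv\pi/2$ and all $Q_j\equiv0$, which means $\xi\in\pi\mathcal M$. Finally, $\max\mathcal H-\min\mathcal H$ is a continuous function of $\xi\in(\R/2\pi\Z)^6$, and the lemma follows by compactness.
\end{proof}

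\begin{rem}
For $D\ge3$ the single terms of $R$ are too large. If all $\xi_e=3\pi/2$ and $\pi z/Y=21\pi/8$, the corresponding term of $G(n)$ has exponent $v_8+8\Lambda(3\pi/8)$. This is why we need \eqref{eq:square}.
\end{rem}

\begin{lem}\label{lem:window}
For a suitable choice of square roots the following holds. If $m\in\mathcal M$, $n\in(1+2\Z)^6$ and $u=n\omega_1-m\omega_2$, then $G(n)-\varepsilon(n,m)G^\vee(m)\psi(u)$ is negligible.
\end{lem}

\begin{proof}
Let $T_i,Q_j$ be evaluated at $\nu$, and let $T_i^\vee,Q_j^\vee$ be their values at $\mu=m-(1,\dots,1)$. Since $u_e=\nu_e\omega_1-\mu_e\omega_2-\omega$, we have, for $j\ge1$,
\begin{align*}
(Q_j-T_i)\omega_1-(Q_j^\vee-T_i^\vee)\omega_2&=\tfrac\omega2+Q_j(u)-T_i(u),\\
(T_i+1)\omega_1-(T_i^\vee+1)\omega_2&=\tfrac\omega2+T_i(u).
\end{align*}
The right sides have angles near $\pi/2$. So $n$ is admissible at $x$ if and only if $m$ is admissible at $X$. We may assume that both are.

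Apply \eqref{eq:recip} to the four factorials in $\Delta_i^2$. As $\nu$ is even, $\sum_{j\ge1}(Q_j-T_i)(Q_j^\vee-T_i^\vee)\equiv T_iT_i^\vee\pmod 2$. We obtain
\begin{equation}\label{eq:Delta}
\Delta_i^2=-Y\frac{\{1\}}{\{1\}^\vee}\,(\Delta_i^\vee)^2\prod_{j=0}^3\mathsf r(Q_j(u)-T_i(u))^2.
\end{equation}
This identity involves only the colours at the $i$th vertex. We fix one square root of the constant and use \eqref{eq:Delta} to choose $\Delta_i$.

Next consider $R$. By \eqref{eq:size}, the exponent of its $z$th term is close to $4\Lambda(\zeta)+4\Lambda(\pi/2-\zeta)$, where $\zeta=\pi z/Y-3\pi/2$. So a term is negligible unless
\[
y=z\omega_1-z^\vee\omega_2-\tfrac32\omega\in\mathbb W
\]
for some integer $z^\vee$. For such terms, the conditions $\max T_i\le z\le\min(Q_1,Q_2,Q_3,k-2)$ are equivalent to the same conditions on $z^\vee$ at $X$. Apply \eqref{eq:recip} to all eight factorials. The arguments of $\s$ are $\omega/2+y$, $y-T_i(u)$ and $\omega/2+Q_j(u)-y$, so the factors $\s$ multiply to $g(y,u)$. The total sign is $-1$ to the power
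\begin{multline*}
z+(z+1)(z^\vee+1)+\sum_i(z-T_i)(z^\vee-T_i^\vee)+\sum_{j\ge1}(Q_j-z)(Q_j^\vee-z^\vee)\\
\equiv z^\vee+1+\sum_jQ_jQ_j^\vee-\sum_iT_iT_i^\vee=z^\vee+1+\frac12\sum_e\nu_e\mu_{e'}\pmod2.
\end{multline*}
In particular it does not depend on $z$. The $z$th term of $R$ is thus the $z^\vee$th term of $R^\vee$ times
\begin{equation}\label{eq:term}
-\varepsilon(n,m)\,Y^{-3}\,\frac{\{1\}^\vee}{\{1\}}\,g(y,u).
\end{equation}

Fix $z^\vee$. In each class, the first coordinate $v$ of $y$ runs over the points of a coset $v_0+\Z$ in $[H/8,3H/8]$. Move the two ends of this interval to midpoints of the coset. The difference between the sum of $g$ and its integral is then a sum of integrals of $g/(\e(\mp(v-v_0))-1)$ over the upper and lower halves of a rectangle of height $2\eta_0H$. The vertical sides are negligible for small $\eta_0$. On the horizontal sides, $g=O(Ee^{O(\eta_0^2+\rho_0)H})$, because its exponent is real on the real axis, and the kernel is $O(e^{-2\pi\eta_0H})$. So these sides are negligible too.

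Thus the sum over $z$ gives $\int_{\mathbb W}g\,dy$, whatever $z^\vee$ is, and the sum over $z^\vee$ gives $R^\vee$. By \eqref{eq:Delta} and \eqref{eq:term}, the remaining constant is
\[
-\frac{\mathcal D\{1\}}{\mathcal D^\vee\{1\}^\vee}\,Y^{-1}=\sqrt{\frac k{2D}}\;Y^{-1}=\frac1{\sqrt{2Y}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:factor}$(iii)$]
Let $\theta=\pi(n/Y-m)$. If $m\in\mathcal M$ and $\|\theta\|\le\rho$, use Lemma~\ref{lem:window} and the estimate of $\Psi-\psi$ above. In all other cases $\chi G$ is small by Lemma~\ref{lem:bound}, and there are only $O(H^6)$ terms with $\chi\ne0$. In those cases $G^\vee\Psi$ either vanishes, if $m\notin\mathcal M$, or is small and summable by $(ii)$, if $\|\theta\|>\rho$.
\end{proof}

\section{Asymptotics of Gaussian integrals}\label{sec:Gauss}

\subsection{Critical points and cone structures}

Put $\eta=4\pi/L$. For $\theta\in\C^\ell$ and $m\in\R_{>0}^\ell$, let
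\[
\mathcal F(\theta)=\sum_BF(\theta_B),\qquad W_m(\theta)=\mathcal F(\theta)-\ii\sum_i\frac{P_i\theta_i^2-2\pi m_i\theta_i}{2r_i}.
\]
The geometry in the next proposition is known near the complete structure (compare~\cite{WY}). We give the argument to show that $L$ is absolute.

\begin{prop}\label{prop:geom}
Let $L$ be large and $0<m_i\le|s_i|/L$ for all $i$.
\begin{enumerate}
\item[$(i)$] $W_m$ has a critical point $\theta^m$ with $\|\theta^m\|\le\eta$ and $\Im\theta^m_i>0$.
\item[$(ii)$] $M$ has a hyperbolic cone structure $M_m$ with cone angles $2\pi m_i$, core lengths $2\Im\theta_i^m/r_i$ and volume $2\Re W_m(\theta^m)$.
\item[$(iii)$] If $m=\mathbf 1=(1,\dots,1)$, then $2W_m(\theta^m)\equiv\Vol(M)+\ii\CS(M)\pmod{\ii\pi^2\Q}$.
\end{enumerate}
\end{prop}

\begin{proof}
$(i)$ Since $F$ is even in each variable, \eqref{eq:Taylor} gives $\partial_i\mathcal F=-\frac12t_i\theta_i\beta_i(\theta)$, where $\beta_i$ is holomorphic and $|\beta_i-1|\le\frac12$ on a polydisc of absolute radius. The critical point equations are
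\begin{equation}\label{eq:fixed}
\theta_i=\frac{2\pi m_i}{2P_i-\ii r_it_i\beta_i(\theta)}.
\end{equation}
The denominator has modulus at least $|s_i|/2$ and negative imaginary part. So the right side maps the polydisc into $\|\theta\|\le\eta$. By Cauchy's estimates, it is a contraction of the latter set for small $\eta$. Its fixed point $\theta^m$ depends analytically on $m$.

$(ii)$ The complement of the link in a block is the union of two regular ideal octahedra, glued along four alternate faces~\cite{CT}. The other faces form four thrice-punctured spheres, which contain all the edges. Pairs of ideal octahedra near the regular pair form a complex manifold of dimension $6$. The logarithmic holonomies of the six meridians define a holomorphic map $\mathsf H$ from it to $\C^6$.

For an edge, let $z$ be the sum of the logarithmic shape parameters of the block along it, minus $\pi\ii$. The holonomy about a puncture is $\pm(z+z')$, where $z,z'$ belong to the two edges ending there. The gluing equations on a sphere say that the numbers $z$ from its two sides add up to $0$. They therefore hold exactly when the three meridian holonomies agree on both sides.

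Consider the link obtained by doubling one block, and divide each octahedron into four tetrahedra. By~\cite[Section~4]{NZ}, the gluing equations and meridian holonomies together have injective derivative at the complete structure. A vector in the kernel of $d\mathsf H$ for one block, extended by zero on the other, would contradict this. Hence $\mathsf H$ is locally biholomorphic.

So, for every fundamental shadow link and every $\theta$ in a polydisc of absolute radius, there is a positively oriented solution of the gluing equations with $\mathsf H(\mathfrak m_i)=2\ii\theta_i$. Characters near the complete one are determined by their meridians. For small positive $\theta$, the holonomy is therefore that of the cone manifold glued from doubles of truncated hyperideal tetrahedra. There $\mathcal L_i$ has length $-2\partial_i\mathcal F$, and the planar band has no twist. With a suitable orientation of hyperbolic space, this gives
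\[
\mathsf H(\mathfrak l_i)=-2\partial_i\mathcal F+\ii\iota_i\theta_i.
\]
By analytic continuation, this holds on the whole polydisc.

Now \eqref{eq:fixed} is Thurston's filling equation $p_i\mathsf H(\mathfrak m_i)+r_i\mathsf H(\mathfrak l_i)=2\pi\ii m_i$. The completion is the cone manifold $M_m$, and its core lengths are $|\Re\mathsf H(\mathfrak m_i)|/r_i$~\cite[Chapter~4]{Th}. For $0<t\le1$ we have
\[
\frac d{dt}\,2\Re W_{tm}(\theta^{tm})=-2\pi\sum_i\frac{m_i\Im\theta_i^{tm}}{r_i}=\frac d{dt}\Vol(M_{tm})
\]
by the Schl\"afli formula. As $t\to0$, both functions tend to $2\mathcal F(0)$, the volume of the link complement.

$(iii)$ Put $u_i=2\ii\theta_i$, $v_i=-2\partial_i\mathcal F$ and $\lambda_i=-u_i/r_i$. At $\theta^{\mathbf 1}$, the number $\lambda_i$ is the complex length of the $i$th core modulo $2\pi\ii\Q$. By \eqref{eq:fixed},
\[
2W_{\mathbf 1}(\theta^{\mathbf 1})=2\mathcal F(0)+\frac1{4\ii}\int_0^{\theta^{\mathbf 1}}\sum_i(u_i\,dv_i-v_i\,du_i)-\frac\pi2\sum_i\lambda_i.
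\]
By the formula of Neumann--Zagier and Yoshida~\cite{NZ,Y,N}, the last two terms give the change of $\Vol+\ii\CS$ under the filling, modulo $\ii\pi^2\Q$. The link complement has invariant trace field $\Q(\ii)$, so its Chern--Simons invariant lies in $\pi^2\Q$~\cite{NY}.
\end{proof}

\begin{lem}\label{lem:ridge}
Let $\eta$ be small, and let $\theta^*=\xi^*+\ii y\in\C^6$ with $\|\theta^*\|\le\eta$ and all $y_e>0$. Put $h=-\Re\nabla F(\theta^*)$ and $f^*=\Re F(\theta^*)+h\cdot\xi^*$. The following hold uniformly for $\xi\in\R^6$.
\begin{enumerate}
\item[$(i)$] $\Psi(\xi+\ii y,j)\,e^{Hh\cdot\xi/\pi}=O\big(e^{Hf^*/\pi-\delta_1H|\xi-\xi^*|^2}\big)$ for an absolute $\delta_1>0$.
\item[$(ii)$] Let $y',h'$ be obtained from $y,h$ by setting the entries in some set of edges to $0$. Then $\Psi(\xi+\ii y',j)\,e^{Hh'\cdot\xi/\pi}=O\big(e^{Hf^*/\pi-|\xi|^2}\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
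By \eqref{eq:Taylor}, $\|h\|\le\eta$ and $|f^*-v_8|\le\eta$. For $\|\xi\|\le\rho/2$, the function $\Re F(\xi+\ii y)+h\cdot\xi$ is uniformly concave and is critical at $\xi^*$. So $(i)$ follows there from Proposition~\ref{prop:factor}$(i)$. For other $\xi$ it follows from Proposition~\ref{prop:factor}$(ii)$, once $\eta$ is small compared with $\rho^2$.

For $(ii)$, consider the entire function
\[
\Xi(\theta,j)=\Psi(\theta,j)\exp\sum_e\Big(1-\frac{\ii Hh_e}{2\pi y_e}\Big)\theta_e^2.
\]
It is even in each variable. It is bounded on the product of the strips $|\Im\theta_e|\le y_e$, by Proposition~\ref{prop:factor}$(ii)$. By $(i)$ and evenness, it is $O(e^{Hf^*/\pi})$ when $\Im\theta_e=\pm y_e$ for all $e$. The maximum principle gives the same bound on the whole product of strips, and in particular at $\Im\theta=y'$.
\end{proof}

\subsection{The functions \texorpdfstring{$\Omega_m$}{Omega}}

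On even Schwartz functions on $\A$, define
\[
(\mathsf Ff)(u')=\frac1{\sqrt{2Y}}\int_\A\e\Big(\frac{\ip u{u'}}2\Big)f(u)\,du,\qquad\mathsf t(u)=\e\Big(\frac{\ip uu-\ip\omega\omega}8\Big),
\]
and let $\mathsf T$ be multiplication by $\mathsf t^2$. We represent $\ip\omega\omega$ by the real number $x-2b-X$, which is $-H-1/(c^2H)$ plus a constant. Up to scalars, $\mathsf F$ and $\mathsf T$ generate the Weil representation. So $(\mathsf F\mathsf T)^3$ is a scalar $\mathsf k$, equal to $\e(-3\ip\omega\omega/4)$ times a constant of modulus $1$ depending only on $\gamma$.

Let $\mathsf U_i$ be the word $U_i$ with $\mathsf F,\mathsf T$ in place of $\mathcal S,\mathcal T$. Both operators are tensor products of an operator on $\R$ and an operator on $\Z/c\Z$. Evaluating the Fresnel integrals, we find that $\mathsf U_i\mathsf t^{\iota_i}$ acts on even functions as the tensor product of a fixed invertible matrix on the classes and the operator with kernel
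\begin{equation}\label{eq:kernel}
\e(\varrho_i\ip\omega\omega)\,H^{-1/2}\,\e\Big({-}\frac{P_iv^2-2vv'+P_i'v'^2}{4r_iH}\Big).
\end{equation}
Here $\varrho_i$ and $P_i'$ are rational numbers independent of $\gamma$ and $H$.

Let $\mathcal E$ be a set of blocks, and let $J$ be the set of components that meet them. Thus $|J|\le6|\mathcal E|$. Fix $u_i\in\A$ for $i\in J$, and put
\[
I_{\mathcal E}=\Big(\bigotimes_{i\notin J}\mathsf U_i\mathsf t^{\iota_i}\Big)\prod_{B\notin\mathcal E}\Psi(u_B).
\]
This is a function of $(u'_i)_{i\notin J}$, even in each variable. We define
\begin{equation}\label{eq:Omega}
\Omega_m(H)=\mathsf k^{-\sigma}\sum_{\epsilon_1,\dots,\epsilon_\ell=\pm1}\epsilon_1\cdots\epsilon_\ell\ I_\varnothing\big((m_i\omega_2-\epsilon_i\omega_1)_i\big).
\end{equation}

\begin{prop}\label{prop:I}
Let $L$ be large and $|s_i|\ge L$ for all $i$.
\begin{enumerate}
\item[$(i)$] Let $u_i'=m_i\omega_2\pm\omega_1$ with integers $m_i\ge1$ for $i\notin J$. Uniformly in $m$ and $(u_i)_{i\in J}$,
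\[
E^{|\mathcal E|}I_{\mathcal E}(u')=O\Big(H^{\ell/2}\,e^{\Vol(M)H/2\pi+7\eta|\mathcal E|H}\prod_{i\notin J}e^{-(m_i-1)l_iH/2}\Big).
\]
\item[$(ii)$] The functions \eqref{eq:Omega} satisfy $(i)$ and $(ii)$ of Theorem~\ref{thm:refined}. The number $V_m$ is independent of $\gamma$, and $V_m\equiv2W_m(\theta^m)\pmod{\ii\pi^2\Q}$.
\end{enumerate}
\end{prop}

\begin{proof}
$(i)$ Write $\theta^{\mathbf 1}=\xi^*+\ii y$. Let $h_B$ and $f_B^*$ be the data of Lemma~\ref{lem:ridge} for $\theta^{\mathbf 1}_B$. The real part of the $i$th critical point equation says that the numbers $h_{B,e}$ along $\mathcal L_i$ add up to $P_iy_i/r_i$. Consequently
\begin{equation}\label{eq:vol}
\frac12\Vol(M)=\sum_Bf_B^*-\pi\sum_i\frac{y_i}{r_i}.
\end{equation}
For $i\notin J$, move the contour to the angles $\xi_i+\ii y_i$ with $\xi_i\in\R$. This is allowed by Proposition~\ref{prop:factor}$(ii)$. On the new contour, the kernel \eqref{eq:kernel} is
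\[
O\Big(H^{-1/2}\exp\Big(\frac{HP_iy_i\xi_i}{\pi r_i}-\frac{Hm_iy_i}{r_i}\Big)\Big).
\]
No block along $\mathcal L_i$ lies in $\mathcal E$, so we can distribute the first term of the exponent among the blocks $B\notin\mathcal E$. Apply Lemma~\ref{lem:ridge}$(ii)$ to each of them, setting to $0$ the entries on the components in $J$. This gives
\[
I_{\mathcal E}(u')=O\Big(H^{\ell/2}\prod_{B\notin\mathcal E}e^{Hf_B^*/\pi}\prod_{i\notin J}e^{-Hm_iy_i/r_i}\Big).
\]
Now use \eqref{eq:vol}, together with $|f_B^*-v_8|\le\eta$, $y_i/r_i=l_i/2\le\eta$ and $|J|\le6|\mathcal E|$.

$(ii)$ Theorem~\ref{thm:refined}$(i)$ is the case $\mathcal E=\varnothing$ of $(i)$. For the expansion, move the contour to $\R^\ell+\ii\Im\theta^m$. By Lemma~\ref{lem:ridge}$(i)$, the integral outside any neighbourhood of $\theta^m$ is exponentially smaller than $e^{HW_m(\theta^m)/\pi}$.

Near $\theta^m$, insert Proposition~\ref{prop:factor}$(i)$, and put $v'=m_iH-\epsilon_i/c$ in \eqref{eq:kernel}. The integrand of \eqref{eq:Omega}, in the variables $\theta$, becomes $H^{\ell/2}\e(\varrho H)e^{HW_m(\theta)/\pi}$ times an asymptotic series in $H^{-1}$ with holomorphic coefficients. Here $\varrho\in\Q$ is independent of $\gamma$. The Hessian of $W_m$ has negative definite real part. So the saddle point method gives the expansion, with $V_m=2W_m(\theta^m)+4\pi^2\ii\varrho$.

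If $c=1$, summing over the signs $\epsilon_i$ shows that the constant term is a non-zero multiple of
\[
\prod_Ba_0(\theta^m_B)\prod_i\sin\frac{\theta_i^m-\pi P_i'm_i}{r_i}.
\]
This is not zero, because $\Im\theta_i^m>0$.
\end{proof}

\section{Witten--Reshetikhin--Turaev invariants}\label{sec:WRT}

We regard a vector indexed by the $\mathrm{SO}(3)$ colours as an odd $2k$-periodic function on the odd integers. We regard a vector indexed by the $\mathrm{SU}(2)$ colours as an odd $2D$-periodic function on $\Z$. Then
\begin{align*}
(\mathcal Sv)(n')&=\frac{-\ii}{\sqrt k}\sum_{n\text{ odd}\bmod 2k}\e\Big(\frac{nn'x}2\Big)v(n),\\
(\mathcal S^\vee w)(m')&=\frac{-\ii}{\sqrt{2D}}\sum_{m\bmod2D}(-1)^{m+m'}\e\Big(\frac{mm'X}2\Big)w(m).
\end{align*}
For such a $w$ and an even Schwartz function $f$ on $\A$, put
\[
\Pi(w\otimes f)(n)=\sum_{m\in\Z}w(m)f(n\omega_1-m\omega_2)\qquad(n\text{ odd}).
\]
This function is odd, and it is $2k$-periodic because $k\omega_1=D\omega_2$. The construction is modelled on the Heisenberg modules over noncommutative tori~\cite{Ri}.

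\begin{lem}\label{lem:Zak}
We have $\mathcal S\Pi=\Pi(\mathcal S^\vee\otimes\mathsf F)$, $\mathcal T\Pi=\Pi(\mathcal T^\vee\otimes\mathsf T)$ and $\kappa=\kappa^\vee\mathsf k$.
\end{lem}

\begin{proof}
For odd $n$, \eqref{eq:pairing} gives
\begin{equation}\label{eq:twist}
\vartheta(n)=(-1)^{(n-1)(m-1)/2}(-1)^{(b-1)(m-1)/2}\,\vartheta^\vee(m)\,\mathsf t(n\omega_1-m\omega_2).
\end{equation}
Squaring proves the claim for $\mathcal T$.

The lattice $2\Z\omega_1\subset\A$ has covolume $2$, and its annihilator under $\e(\ip\cdot\cdot/2)$ is $\Z\omega_2$. So Poisson summation gives
\[
\sum_{n\text{ odd}}\e\Big(\frac{nn'x}2\Big)f(n\omega_1-m\omega_2)=\frac{\sqrt{2Y}}2\sum_{m'\in\Z}(-1)^{m+m'}\e\Big(\frac{mm'X}2\Big)(\mathsf Ff)(n'\omega_1-m'\omega_2).
\]
Multiply by $-\ii w(m)/\sqrt k$ and sum over $m$ modulo $2D$. As $k=DY$, this proves the claim for $\mathcal S$. The last claim follows because $\Pi\ne0$.
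\end{proof}

Let $1\le m\le D-1$. Apply $U_i\Pi=\Pi(U_i^\vee\otimes\mathsf U_i)$ to the $m$th basis vector $w$, and evaluate at the colour $1$. For every even Schwartz function $f$, we obtain
\begin{equation}\label{eq:unfold}
\sum_{n\text{ odd}}(U_i)_{1n}\,f(n\omega_1-m\omega_2)=\sum_{m'\ne0}(U_i^\vee)_{m'm}\,(\mathsf U_if)(\omega_1-m'\omega_2).
\end{equation}
The term $m'=0$ is absent because $(U_i^\vee)_{m'm}$ is odd in $m'$.

The signs in Proposition~\ref{prop:factor}$(iii)$ cancel those in \eqref{eq:twist}, by the following lemma.

\begin{lem}\label{lem:signs}
Let $m\in\Z^\ell$ and $\mu=m-\mathbf 1$. If $m_B\in\mathcal M$ for every block along $\mathcal L_i$, then
\[
\sum_{e\subset\mathcal L_i}\mu_{e'}\equiv\iota_i\mu_i\pmod 2,
\]
where $\mu_{e'}$ is the entry on the edge opposite to $e$ in its block. If $m_B\in\mathcal M$ for all blocks, then $\sum_i\iota_i\mu_i$ is even.
\end{lem}

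\begin{proof}
The condition $m_B\in\mathcal M$ says that $\mu$ has even sum at each vertex of $B$. Orient $\mathcal L_i$. The triangle to the left of an edge $e\subset\mathcal L_i$ has two other sides, one at each end of $e$, and they meet $e'$ at a vertex. So $\mu_{e'}$ is congruent to the sum of their entries.

Add these congruences along $\mathcal L_i$. At an untwisted sphere, the two left sides are glued together and contribute $0$. At a twisted sphere, they end at the two other marked points and contribute $\mu_i$. This proves the first claim. For the second, add the even sums at all twisted spheres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refined}]
By Proposition~\ref{prop:I}$(ii)$, it remains to prove \eqref{eq:refined}. Let $\delta$ be as in Proposition~\ref{prop:factor}. Take $L$ so large that the results of Section~\ref{sec:Gauss} hold and $7\eta\le\delta/2$.

Since $G$ vanishes on non-admissible tuples, \eqref{eq:statesum} can be written as
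\[
Z(M;x)=\kappa^{-\sigma}\sum_{m\in\{0,\dots,D\}^\ell}\ \sum_{n\in(1+2\Z)^\ell}\ \prod_i(U_i)_{1n_i}\vartheta(n_i)^{\iota_i}\prod_B\chi(n_B,m_B)G(n_B).
\]
Put $u_i=n_i\omega_1-m_i\omega_2$. In each block, write
\[
\chi(n_B,m_B)G(n_B)=\varepsilon(n_B,m_B)G^\vee(m_B)\Psi(u_B)+\mathrm{err}(n_B,m_B),
\]
and expand the product. Let $Z_{\mathcal E}$ be the part in which the blocks of $\mathcal E$ contribute $\mathrm{err}$. Let $J$ be the set of components that meet $\mathcal E$.

Fix $m$ with $G^\vee(m_B)\ne0$ for all $B\notin\mathcal E$, and fix $(n_i)_{i\in J}$. For $i\notin J$ we have $1\le m_i\le D-1$. Rewrite $\vartheta(n_i)$ by \eqref{eq:twist}. By Lemma~\ref{lem:signs}, the signs that depend on $n_i$ multiply to $1$. What remains is an even Schwartz function of $u_i$, so we can apply \eqref{eq:unfold} in each variable $i\notin J$. Up to factors independent of $(n_i)_{i\notin J}$, the sum over these variables is
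\begin{equation}\label{eq:partial}
\sum_{m_i'\ne0\ (i\notin J)}\ \prod_{i\notin J}(U_i^\vee)_{m_i'm_i}\vartheta^\vee(m_i)^{\iota_i}\cdot I_{\mathcal E}\big((\omega_1-m_i'\omega_2)_{i\notin J}\big).
\end{equation}

Suppose that $\mathcal E\ne\varnothing$. The entries of $U_i$ and $U_i^\vee$ have modulus at most $1$, and $G^\vee$ is bounded for bounded $D$. Estimate \eqref{eq:partial} by evenness and Proposition~\ref{prop:I}$(i)$. Then sum over $(n_i)_{i\in J}$ by Proposition~\ref{prop:factor}$(iii)$. We get
\[
Z_{\mathcal E}=O\big(H^{\ell/2}e^{\Vol(M)H/2\pi-(\delta-7\eta)|\mathcal E|H}\big)=O\big(e^{(\Vol(M)-\delta)H/2\pi}\big).
\]

Suppose that $\mathcal E=\varnothing$. By the second part of Lemma~\ref{lem:signs}, the remaining signs from \eqref{eq:twist} multiply to $1$. Multiply \eqref{eq:partial} by $\kappa^{-\sigma}\prod_BG^\vee(m_B)$ and sum over $m$. The sum over $m$ is the state sum \eqref{eq:statesum} of the $\mathrm{SU}(2)$ theory at $X$. Since $\kappa=\kappa^\vee\mathsf k$, we obtain exactly
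\[
Z_\varnothing=\mathsf k^{-\sigma}\sum_{m'\in(\Z\smallsetminus\{0\})^\ell}Z^\vee(M,m';X)\,I_\varnothing\big((\omega_1-m_i'\omega_2)_i\big).
\]
The first factor in the sum is odd in each $m_i'$, and $I_\varnothing$ is even in each variable. By \eqref{eq:Omega}, this is the sum in \eqref{eq:refined}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:ZHS}]
The manifold $M=M_{\mathbf 1}$ is hyperbolic by Proposition~\ref{prop:geom}. For bounded $D$, the numbers $Z^\vee(M,m;X)$ are bounded uniformly in $m$. By Theorem~\ref{thm:refined}$(i)$, the terms with $m\ne\mathbf 1$ in \eqref{eq:refined} are together exponentially smaller than $e^{\Vol(M)H/2\pi}$. So Theorem~\ref{thm:main} holds with $V=V_{\mathbf 1}$ and $\Phi_\gamma=\Phi_{\gamma,\mathbf 1}$. The congruence for $V$ follows from Propositions~\ref{prop:geom}$(iii)$ and~\ref{prop:I}$(ii)$.

For the corollary, note that $\mathsf w(x+1)=-\mathsf w(x)$. Multiplying $\gamma$ by translations, and translating $X$ accordingly, does not change $cX+d$ or $H$. So we may assume \eqref{eq:gamma}, and then $X$ has odd numerator. We have $Z(M;\gamma X)=2\mathsf w(\gamma X)/\sqrt k$ and $Z^\vee(M;X)=2\mathsf w(X)/\sqrt{2D}$. Since $k=D(cX+d)$, the claim follows with $\Phi'_\gamma=\pm\Phi_\gamma/\sqrt2$.
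\end{proof}

\end{document}
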